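\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

{\large\bfseries Topological recursion for monotone Hurwitz numbers at arbitrary coupling}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\emph{Abstract.} Monotone Hurwitz numbers are the Taylor coefficients, at zero coupling, of the large $N$ expansion of the Harish-Chandra--Itzykson--Zuber integral. Do, Dyer and Mathews showed that topological recursion computes these coefficients. We prove that it computes the integral itself, to all orders in $1/N$ and at every positive coupling. The two matrices may have any finite number of distinct real eigenvalues, provided that no proper partial sum of the normalised multiplicities of one equals a partial sum for the other. This condition is sharp, since a phase transition occurs whenever it fails. The proof rests on an elliptic difference equation in the multiplicities.

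\medskip\hrule
\tableofcontents

\section{Introduction}

A monotone Hurwitz number counts transitive factorisations of a permutation into transpositions whose larger entries weakly increase. Goulden, Guay-Paquet and Novak~\cite{GGN} introduced these numbers to describe the Harish-Chandra--Itzykson--Zuber (HCIZ) integral
\[
I_N=\int_{U(N)}\exp\big(tN\Tr AUBU^{-1}\big)\,\dd U .
\]
Each Taylor coefficient of $\log I_N$ at $t=0$ has an expansion in $1/N$, whose terms are double monotone Hurwitz numbers.

Do, Dyer and Mathews~\cite{DDM} proved that the single monotone Hurwitz numbers are produced by the topological recursion of Eynard and Orantin~\cite{EO} on the curve $x=(z-1)/z^2$, $y=-z$. Their theorem has been extended to double Hurwitz numbers with polynomial and rational weights~\cite{ACEH,BDKS}, to internal faces~\cite{BCCG}, and to a non-orientable deformation~\cite{CDO}. The recursion for matrix models in an external field had also been derived from formal loop equations~\cite{EP}. All of these results are identities of formal power series. They do not determine the asymptotics of $I_N$ at any given $t>0$.

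On the analytic side, the leading order of $\log I_N$ is known at all real couplings, by work of Matytsin~\cite{Mat} and Guionnet and Zeitouni~\cite{GZ}. The expansion to all orders is known for sufficiently small coupling, by work of Guionnet and Novak~\cite{GN} and Novak~\cite{Nov}. For larger couplings we know of results only in special regimes. These include matrices of finite rank~\cite{GM}, the case of two eigenvalues on each side, which is a one-matrix model~\cite{BG,DK1}, and the associated non-intersecting Brownian motions at low temperature~\cite{DK2}.

In this paper we upgrade the theorem of Do, Dyer and Mathews, in its double form, from a formal identity at $t=0$ to an asymptotic expansion valid for all $t>0$. Fix real numbers $a_1<\dots<a_p$ and $b_1<\dots<b_q$, probability vectors $\alpha\in\R_{>0}^p$ and $\beta\in\R_{>0}^q$, and a coupling $t\ge0$. We call $\theta=(t,a,b,\alpha,\beta)$ \emph{non-resonant} if
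\[
\alpha_1+\dots+\alpha_i\ne\beta_1+\dots+\beta_k\qquad\text{for all }1\le i<p\text{ and }1\le k<q,
\]
and we write $\cP$ for the set of non-resonant parameters. When $N\alpha$ and $N\beta$ are integral, $I_N(\theta)$ denotes the integral in which $A$ has eigenvalues $a_i$ with multiplicities $N\alpha_i$ and $B$ has eigenvalues $b_k$ with multiplicities $N\beta_k$. We obtain $I_N(\theta;x_1,\dots,x_n)$ by replacing $n$ copies of $a_1$ with $x_1,\dots,x_n\in\R$.

For $t>0$, a \emph{spectral curve} for $\theta$ is $\mathbb{CP}^1$ with functions
\begin{equation}\label{eq:curve}
x(z)=a_1+\sum_{k=1}^q\frac{\beta_ks_kz}{1-tw_kz},\qquad y(z)=tb_1+\sum_{i=1}^p\frac{\alpha_ir_i}{z-u_i}.
\end{equation}
Here $r_i,s_k>0$, $r_1=1$, $0=u_1<\dots<u_p$, $0=w_1<\dots<w_q$ and $tu_pw_q<1$. With $v_k=1/(tw_k)$, we require
\begin{equation}\label{eq:cond}
x(u_i)=a_i,\qquad y(v_k)=tb_k,\qquad \Res_{u_i}y\,\dd x=\alpha_i,\qquad \Res_{v_k}x\,\dd y=\beta_k.
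\end{equation}
The function $x$ maps the interval $\{z\in\R: tw_qz<1\}$ increasingly onto $\R$, and we write $z_j$ for the preimage of $x_j$. From the correlation differentials $\omega_{g,h}$ of the topological recursion we form
\[
F_{g,h}(z_1,\dots,z_h)=\int_0^{z_1}\!\!\cdots\int_0^{z_h}\omega_{g,h},
\]
after subtracting $\sum_i\alpha_i\,\dd x/(x-a_i)$ from $\omega_{0,1}$ and $\dd x_1\dd x_2/(x_1-x_2)^2$ from $\omega_{0,2}$.

\begin{theorem}\label{thm:main}
Every non-resonant $\theta$ with $t>0$ has exactly one spectral curve. As $N\to\infty$,
\begin{align}
\log\frac{I_N(\theta;x_1,\dots,x_n)}{I_N(\theta)}&\sim\sum_{g\ge0}\sum_{h\ge1}\frac{N^{2-2g-h}}{h!}\sum_{j_1,\dots,j_h=1}^nF_{g,h}(z_{j_1},\dots,z_{j_h}),\label{eq:main1}\\
\log I_N(\theta)&\sim\sum_{g\ge0}N^{2-2g}F_g(\theta),\qquad\text{where}\quad\frac{\partial F_g}{\partial a_i}=\alpha_i\,\frac{\dd F_{g,1}}{\dd x}(u_i).\label{eq:main2}
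\end{align}
Both expansions are uniform on compact subsets of $\cP\times\R^n$, and the coefficient of each power of $N$ is real-analytic there. The Taylor series of $F_g$ at $t=0$ is the generating function of the genus $g$ double monotone Hurwitz numbers.
\end{theorem}

The recursion is defined when the zeroes of $\dd x$ are simple, which holds on a dense open subset of $\cP$. Elsewhere the coefficients are understood by continuity. Since $F_g$ vanishes at $t=0$ and $t\partial_tF_g=\sum a_i\partial_{a_i}F_g$, the recursion determines $F_g$.

For $p=1$, the Taylor expansion of~\eqref{eq:main1} at $t=0$ is the formal theorem for double monotone Hurwitz numbers, of which the theorem of~\cite{DDM} is a limiting case. We use that formal theorem as an input. For $n=1$, the right side of~\eqref{eq:main1} is the logarithm of the wave function, with $\hbar=1/N$.

Theorem~\ref{thm:main} shows that the monotone Hurwitz generating functions continue analytically along the whole positive axis, and that the integral follows this continuation. The hypothesis cannot be removed.

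\begin{theorem}\label{thm:res}
If $(\alpha,\beta)$ is resonant, then for every $a$ and $b$ there is a $t>0$ at which $\lim N^{-2}\log I_N$ is not a real-analytic function of $(t,a,b)$.
\end{theorem}

We do not obtain an expansion for resonant multiplicities, even below the transition. Nor do we treat continuous spectra, for which the spectral curve is not compact.

The paper is organised as follows.
\begin{itemize}
\item Section~\ref{sec:hur} recalls the monotone Hurwitz numbers and derives difference equations for $I_N$ in the multiplicities.
\item Section~\ref{sec:tr} recalls the topological recursion, constructs the spectral curve, and treats small coupling at the formal level.
\item Section~\ref{sec:proof} analyses the difference equations and proves Theorem~\ref{thm:main}.
\item Section~\ref{sec:app} proves Theorem~\ref{thm:res} and works out the case of two eigenvalues.
\end{itemize}

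\section{Monotone Hurwitz numbers}\label{sec:hur}

\subsection{Definition and motivation}

\begin{definition}
Let $\mu=(\mu_1,\dots,\mu_h)$ and $\nu=(\nu_1,\dots,\nu_l)$ be tuples of positive integers with sum $d$. The \emph{double monotone Hurwitz number} $\vec H_g(\mu;\nu)$ is $1/d!$ times the number of tuples $(\sigma_0,\sigma_1,\dots,\sigma_m)$ in $S_d$, with $m=2g-2+h+l$, such that
\begin{itemize}
\item $\sigma_0$ and $\sigma_0\sigma_1\cdots\sigma_m$ have labelled cycles of lengths $\nu$ and $\mu$, respectively;
\item $\sigma_1,\dots,\sigma_m$ are transpositions whose larger entries weakly increase; and
\item the tuple generates a transitive subgroup.
\end{itemize}
\end{definition}

The single numbers of~\cite{DDM} are $\vec H_g(\mu;1,\dots,1)/d!$. For a finitely supported measure $\rho$, define formal series in $t$ by
\begin{gather*}
H_{g,h}(x_1,\dots,x_h)=\sum_{l\ge1}\frac{(-1)^{h+l}}{l!}\sum_{\mu,\nu}\vec H_g(\mu;\nu)\,t^{d}\prod_{j=1}^hx_j^{\mu_j}\prod_{j=1}^l\Big(\sum_k\beta_kb_k^{\nu_j}\Big),\\
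\cH_{g,h}[\rho](x_1,\dots,x_h)=\sum_{e\ge0}\frac1{e!}\int H_{g,h+e}(x_1,\dots,x_h,\,\cdot\,)\,\dd\rho^{\otimes e},
\end{gather*}
with $H_{g,0}=0$. The generating function in Theorem~\ref{thm:main} is $\cH_{g,0}[\sum_i\alpha_i\delta_{a_i}]$.

\begin{proposition}[\cite{GGN}]\label{pro:ggn}
Let $\rho$ be the empirical spectral measure of $A$. For $d\le N$, the coefficient of $t^d$ in $\log I_N$ is the convergent series $\sum_gN^{2-2g}\,[t^d]\,\cH_{g,0}[\rho]$.
\end{proposition}

\subsection{Difference equations}

For real multisets $X$ and $Y$ of size $N$, regarded as diagonal matrices, put
\[
J(X,Y)=\int_{U(N)}\exp\big(T\Tr XUYU^{-1}\big)\,\dd U>0.
\]
We keep $T\ge0$ fixed while $N$ varies. The next identities are of the bilinear type familiar from multi-component KP theory~\cite{AMV}. Related sum rules appear in~\cite{DK1}.

\begin{lemma}\label{lem:id}
If $|X|=|Y|=N$, then
\begin{multline}\label{eq:dj}
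J(X+x,Y+y)J(X+x',Y+y')-J(X+x,Y+y')J(X+x',Y+y)\\
=\frac{T(x'-x)(y'-y)}{N+1}\,J(X,Y)\,J(X+x+x',Y+y+y').
\end{multline}
If $|X|+1=|Y|=N$ and $y\in Y$, put
\[
Q(x,x';y)=\frac{J(X+x+x',Y+y)\,J(X,Y-y)}{J(X+x,Y)\,J(X+x',Y)}.
\]
Then, with $\partial_y$ acting on a single element of $Y$,
\begin{equation}\label{eq:der}
\partial_y\log\frac{J(X+x',Y)}{J(X+x,Y)}=\frac TN\,(x'-x)\,Q(x,x';y)\qquad\text{and}\qquad\frac1N\sum_{y\in Y}Q(x,x';y)=1.
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume that $T>0$ and that the points are distinct. The HCIZ formula expresses $J$ as $T^{-N(N-1)/2}\prod_{j<N}j!$ times $\det(e^{Txy})_{x\in X,y\in Y}$, divided by the two Vandermonde determinants. So~\eqref{eq:dj} is the Desnanot--Jacobi identity. Apply it to $(X,Y-y)$ and let $y'\to y$ to obtain the first formula in~\eqref{eq:der}. Translating $Y$ by a scalar shows that $\sum_y\partial_y\log J$ is $T$ times the trace of the first argument. Summing the first formula over $y$ therefore gives the second.
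\end{proof}

Let $\Lambda$ be the lattice of vectors $c=(c_1,\dots,c_p;c'_1,\dots,c'_q)$ with $\sum c_i=\sum c'_k$. It is generated by the vectors $\xi_{ik}$ that increase $c_i$ and $c'_k$ by one. Note that $\xi_{ik}+\xi_{jl}=\xi_{il}+\xi_{jk}$. For a function $\varphi$ on $\Lambda$, write
\[
\Delta_{ik}\varphi(c)=\varphi(c+\xi_{ik})-\varphi(c),\qquad \delta_{ik}\varphi(c)=\Delta_{ik}^2\varphi(c-\xi_{ik}),\qquad P_{ik,jl}=\exp\Delta_{ik}\Delta_{jl}\varphi .
\]
A \emph{$d$th difference} is a product of $d$ of the operators $\Delta_{ik}$ applied to $\varphi$. Consider the system
\begin{gather}
\sum_k\beta_k\,P_{ik,jk}(c-\xi_{ik})=1,\tag{E1}\label{E1}\\
\sum_i\alpha_i\,P_{ik,il}(c-\xi_{ik})=1,\tag{E2}\label{E2}\\
P_{ik,jl}(c)^{-1}-P_{il,jk}(c)^{-1}=t(a_j-a_i)(b_l-b_k),\tag{E3}\label{E3}
\end{gather}
for all values of the free indices. We call it \emph{frozen} when its coefficients are given by a fixed $\theta$.

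Let $f_0(c)$ be $\log J$ for the multisets in which $a_i$ and $b_k$ have multiplicities $c_i$ and $c'_k$, and put $N=\sum c_i$. By Lemma~\ref{lem:id} and its mirror image, $f_0$ satisfies the system with the variable coefficients $(\alpha,\beta)=c/N$ and $t=T/(N+1)$.

\subsection{The staircase}

Let $\theta\in\cP$. Cut $[0,1]$ into consecutive intervals of lengths $\alpha_i$, and again into intervals of lengths $\beta_k$. The \emph{staircase} consists of the pairs $(i,k)$ whose intervals overlap. By non-resonance it is a path from $(1,1)$ to $(p,q)$, each step of which increases one coordinate by one. Hence its $p+q-1$ vectors $\xi_{ik}$ form a basis of $\Lambda$.

\begin{lemma}\label{lem:quad}
If $\Phi$ has bounded second differences on $\Lambda$, and $\delta_{ik}\Phi$ is constant for each $(i,k)$ on the staircase, then $\Phi$ is a polynomial of degree at most two.
\end{lemma}

\begin{proof}
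In the staircase coordinates, $\Phi$ is a quadratic plus a function that is affine in each variable separately. So it is a polynomial, and boundedness limits its degree.
\end{proof}

By polarisation, the second differences of a quadratic $\Phi$ can be written uniquely as
\begin{equation}\label{eq:ell}
\Delta_{ik}\Delta_{jl}\Phi=\ell'_{ij}+\ell''_{kl}-\ell_{il}-\ell_{jk},
\end{equation}
where $\ell'$ and $\ell''$ are symmetric with zero diagonal. Indeed, $-2\ell_{ik}$, $-2\ell'_{ij}$ and $-2\ell''_{kl}$ are the values of the Hessian form on $\xi_{ik}$, $\xi_{i1}-\xi_{j1}$ and $\xi_{1k}-\xi_{1l}$.

The following lemma is the source of our a priori estimates.

\begin{lemma}\label{lem:rigid}
Let $\varphi_\nu$ be functions on sets exhausting $\Lambda$. Suppose that they satisfy \eqref{E1}--\eqref{E3} with coefficients that converge, at each point, to those of $\theta\in\cP$. If $M_\nu\to\infty$ and $\varphi_\nu/M_\nu$ converges pointwise to a function $\Phi$ with bounded second differences, then $\Phi$ is affine.
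\end{lemma}

\begin{proof}
Fix $c$ and put $\Pi_{ik}=\alpha_i\beta_k\exp\delta_{ik}\varphi_\nu(c)$. By \eqref{E1} and \eqref{E2}, this matrix has row sums $\alpha$ and column sums $\beta$. For $i<j$ and $k<l$, equation \eqref{E3} gives
\[
\varphi_\nu(c+\xi_{il})+\varphi_\nu(c+\xi_{jk})\le\varphi_\nu(c+\xi_{ik})+\varphi_\nu(c+\xi_{jl}).
\]
Adding the same inequality at $c-\xi_{ik}-\xi_{jl}$ yields $\Pi_{il}\Pi_{jk}\le\Pi_{ik}\Pi_{jl}$. So the support of any limit point of $\Pi$ is closed under coordinatewise minimum and maximum.

Let $(i,k)$ be on the staircase. The row and column sums force the support to contain a point $({\ge}\,i,{\le}\,k)$ and a point in row $i$. Their minimum has the form $(i,{\le}\,k)$. Likewise the support contains a point $({\le}\,i,k)$, and hence the maximum $(i,k)$ of the two. Thus $\delta_{ik}\varphi_\nu(c)$ is bounded, and $\delta_{ik}\Phi=0$.

By Lemma~\ref{lem:quad}, $\Phi$ has the form~\eqref{eq:ell}, with $\ell=0$ on the staircase. Taking logarithms in \eqref{E1}--\eqref{E3} and dividing by $M_\nu$ gives
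\[
\ell'_{ij}=\min_k(\ell_{ik}+\ell_{jk}),\qquad \ell''_{kl}=\min_i(\ell_{ik}+\ell_{il}),\qquad \ell_{il}+\ell_{jk}\le\max(\ell_{ik}+\ell_{jl},\,\ell'_{ij}+\ell''_{kl}).
\]
The case $i=j$ shows that $\ell\ge0$. The staircase has a step between any two adjacent rows and between any two adjacent columns, so $\ell'_{i,i+1}=\ell''_{k,k+1}=0$. The inequality now shows that if $\ell$ vanishes at $(i,k)$ and $(i+1,k+1)$, then it vanishes at $(i,k+1)$ and $(i+1,k)$. Every monotone path from $(1,1)$ to $(p,q)$ arises from the staircase by flipping corners. Hence $\ell=0$, and then $\ell'=\ell''=0$.
\end{proof}

\section{Topological recursion and the spectral curve}\label{sec:tr}

\subsection{Topological recursion}

Let $x$ and $y$ be rational functions. Suppose that the zeroes of $\dd x$ are simple, and that $\dd y$ is regular and non-zero at each of them. Put $\omega_{0,1}=y\,\dd x$ and $\omega_{0,2}=\dd z_1\dd z_2/(z_1-z_2)^2$. For $2g-2+h>0$ and $S=\{2,\dots,h\}$, define
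\[
\omega_{g,h}(z_1,z_S)=\sum_{\dd x(\zeta)=0}\Res_{z=\zeta}\frac{\omega_{g-1,h+1}(z,\bar z,z_S)+\sum^\circ\omega_{g_1,|S_1|+1}(z,z_{S_1})\,\omega_{g_2,|S_2|+1}(\bar z,z_{S_2})}{(z_1-z)\,(y(z)-y(\bar z))\,\dd x(z)}\,\dd z_1 .
\]
Here $z\mapsto\bar z$ is the local involution at $\zeta$. The inner sum runs over $g_1+g_2=g$ and $S_1\sqcup S_2=S$, omitting terms that contain $\omega_{0,1}$. This is the convention of~\cite{DDM} with the sign of $y$ reversed. The poles of these $\omega_{g,h}$ lie at the zeroes of $\dd x$.

We use two published results. The first is the variational formula.

\begin{proposition}[\cite{EO}]\label{pro:var}
Suppose that an analytic family of such curves satisfies $\dot y\,\dd x-\dot x\,\dd y=\int_\gamma\omega_{0,2}$, for a path $\gamma$ avoiding the zeroes of $\dd x$. Then $\dot\omega_{g,h}=\int_\gamma\omega_{g,h+1}$, where the derivative is taken at fixed $x(z_1),\dots,x(z_h)$.
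\end{proposition}

The second is the theorem of Bychkov, Dunin-Barkowski, Kazarian and Shadrin for the curve $x=z/G(S(z))$, with $G$ and $S$ rational. We take $G(u)=1/(1+u)$ and $S(z)=\sum_k\beta_kb_kz/(1-b_kz)$. The choice $S(z)=z$ would give the theorem of~\cite{DDM}.

\begin{proposition}[\cite{BDKS}]\label{pro:bdks}
Let $x=\sum_k\beta_kz/(1-b_kz)$ and $y=1/z$, and suppose that the zeroes of $\dd x$ are simple. Form $F_{g,h}$ as in the introduction, with $p=1$ and $a_1=0$. Then its expansion in $x_1,\dots,x_h$ at the origin is $H_{g,h}$ at $t=1$.
\end{proposition}

\subsection{Existence and uniqueness}

Write $\lambda=e^{\ell}$, $\lambda'=e^{\ell'}$ and $\lambda''=e^{\ell''}$ in~\eqref{eq:ell}. A quadratic function solves the frozen system if and only if
\begin{equation}\label{eq:alg}
\sum_k\frac{\beta_k\lambda'_{ij}}{\lambda_{ik}\lambda_{jk}}=1,\qquad\sum_i\frac{\alpha_i\lambda''_{kl}}{\lambda_{ik}\lambda_{il}}=1,\qquad\lambda_{il}\lambda_{jk}-\lambda_{ik}\lambda_{jl}=t(a_j-a_i)(b_l-b_k)\lambda'_{ij}\lambda''_{kl}.
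\end{equation}
The last equation is a Ptolemy relation, and the $\lambda$ are rescaled lambda lengths in the sense of Penner~\cite{Pen}. On the other hand, the conditions~\eqref{eq:cond} read
\begin{equation}\label{eq:chart}
\begin{aligned}
\sum_k\frac{\beta_kr_is_k}{(1-tu_iw_k)^2}&=1,&\qquad\sum_k\frac{\beta_ks_ku_i}{1-tu_iw_k}&=a_i-a_1,\\
\sum_i\frac{\alpha_ir_is_k}{(1-tu_iw_k)^2}&=1,&\sum_i\frac{\alpha_ir_iw_k}{1-tu_iw_k}&=b_k-b_1,
\end{aligned}
\end{equation}
and these make sense at $t=0$ as well. The equations on the left have one linear dependence. After dropping the lower left equation with $k=1$, we have $2p+2q-3$ equations in as many unknowns.

The two systems are equivalent, by the formulas
\begin{equation}\label{eq:dict}
\lambda_{ik}=\frac{1-tu_iw_k}{\sqrt{r_is_k}},\qquad(a_j-a_i)\lambda'_{ij}=\frac{u_j-u_i}{\sqrt{r_ir_j}},\qquad(b_l-b_k)\lambda''_{kl}=\frac{w_l-w_k}{\sqrt{s_ks_l}}.
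\end{equation}
Substitution shows that a solution of~\eqref{eq:chart} gives a solution of~\eqref{eq:alg}. Conversely, given a positive solution of~\eqref{eq:alg}, define $r,s,u,w$ by the instances of~\eqref{eq:dict} for $\lambda_{i1}$, $\lambda_{1k}$, $\lambda'_{1j}$ and $\lambda''_{1l}$. The Ptolemy relation then gives the formula for every $\lambda_{ik}$, so $tu_iw_k<1$. The other equations of~\eqref{eq:alg} give~\eqref{eq:chart} and the rest of~\eqref{eq:dict}, which orders the $u_i$ and the $w_k$. The same computation identifies first order deformations of the two systems.

The strategy of the next proof is modelled on the treatment of rational Harnack curves by Kenyon and Okounkov~\cite{KO}.

\begin{proposition}\label{pro:curve}
For $\theta\in\cP$, the system~\eqref{eq:alg} has a unique positive solution. It has no non-zero first order deformation at fixed $\theta$, and it is real-analytic in $\theta$. For $t>0$, the zeroes of $\dd x$ are non-real and are not zeroes of $\dd y$.
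\end{proposition}

\begin{proof}
At $t=0$, the equations~\eqref{eq:chart} are solved successively by $r_i=s_k=1$, $u_i=a_i-a_1$ and $w_k=b_k-b_1$, and their Jacobian is invertible.

Now take any solution with $t>0$. The function $x$ has simple real poles and positive derivative between them, so $\dd x$ has no zero on $\mathbb{RP}^1$. At a point $z_0$ of the upper half-plane we have $\operatorname{Im}x>0>\operatorname{Im}y$. So $x+\kappa y$ is real at $z_0$ for some $\kappa>0$. This function has degree $p+q$. It takes every real value on each of the $p+q-2$ intervals between consecutive $u_i$ or consecutive $v_k$. The only other solutions of $x+\kappa y=(x+\kappa y)(z_0)$ are therefore $z_0$ and its conjugate, and both are simple. Hence $\dd x$ and $\dd y$ have no common zero.

Consider a first order deformation at fixed $\theta$. Near $u_i$, the difference $y-\alpha_i/(x-a_i)$ is a holomorphic function of $x$. Near $v_k$, the difference $x-\beta_k/(y-tb_k)$ is a holomorphic function of $y$. So the form $\dot y\,\dd x-\dot x\,\dd y$ has no poles, and it vanishes. Thus $\dot x/\dd x=\dot y/\dd y$ is a holomorphic vector field on $\mathbb{CP}^1$. It vanishes at $0$ and $\infty$, because $x(0)$ and $y(\infty)$ are fixed. Since $x'(0)=1/r_1=1$ is fixed too, the vector field is zero. So the deformation is trivial, and the Jacobian of~\eqref{eq:chart} is invertible.

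Fix $(a,b,\alpha,\beta)$. The set of solutions with $0\le t\le t_0$ is compact. Otherwise $M=\max(|\ell|,|\ell'|,|\ell''|)$ would tend to infinity along a sequence, and the corresponding quadratic functions would contradict Lemma~\ref{lem:rigid}. By the implicit function theorem this set is a covering space of $[0,t_0]$. It has one sheet, by the case $t=0$. Analyticity also follows from the implicit function theorem.
\end{proof}

\subsection{Small coupling}

We next add internal faces to Proposition~\ref{pro:bdks}, by the deformation method of~\cite{BCCG}.

\begin{proposition}\label{pro:formal}
Let $t=1$, $a_1=b_1=0$ and $\rho=\sum\alpha_i\delta_{a_i}$. Suppose that the curve of Proposition~\ref{pro:bdks} has simple ramification. Then $F_{g,h}$ is analytic in $a,x_1,\dots,x_h$ near the origin, with Taylor series $\cH_{g,h}[\rho]$.
\end{proposition}

\begin{proof}
At $a=0$, the equations~\eqref{eq:chart} have the solution $u_i=0$, $r_i=s_k=1$, $w_k=b_k$. The Jacobian is invertible there for every $\alpha$ with sum one. So the solution extends analytically to small $a$ and to $\alpha$ in a complex neighbourhood of the closed simplex. The zeroes of $\dd x$ stay simple and away from $z=0$, so $F_{g,h}$ is analytic in all of the variables.

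Differentiate with respect to $\alpha_i$, where $i\ge2$ and $\alpha_1=1-\alpha_2-\dots-\alpha_p$. By the local descriptions in the previous proof, $\dot y\,\dd x-\dot x\,\dd y$ has only simple poles, with residues $1$ at $u_i$ and $-1$ at $0$. It therefore equals $\int_0^{u_i}\omega_{0,2}$. Regarding the $F_{g,h}$ as functions of the $x_j$, Proposition~\ref{pro:var} gives
\[
\partial_{\alpha_i}F_{g,h}(x_1,\dots,x_h)=F_{g,h+1}(x_1,\dots,x_h,a_i).
\]
The terms subtracted from $\omega_{0,1}$ and $\omega_{0,2}$ are compatible with this equation. The series $\cH_{g,h}[\rho]$ satisfy the same equations. At $\alpha=(1,0,\dots,0)$ the two families agree, by Proposition~\ref{pro:bdks}. Hence all of their $\alpha$-derivatives agree at that point.
\end{proof}

\section{Topological recursion at arbitrary coupling}\label{sec:proof}

We first show that the solution of the difference equations is locally close to the quadratic function given by the spectral curve. We then improve this to a complete expansion, and finally identify its coefficients at $t=0$. The second step follows the principle, used by M\'at\'e, Nevai and Zaslavsky~\cite{MNZ} in one dimension, that a convergent solution of a non-degenerate recurrence has an asymptotic expansion.

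\subsection{Expansions on the lattice}

A \emph{family} is a function of $(T,a,b,x_1,\dots,x_n,c)$, defined when the entries of $c$ are large. Differences act on $c$ alone. We put $\theta=(T/N,a,b,c/N)$ and $\vartheta=(\theta,x_1,\dots,x_n)$. A sequence of arguments is \emph{admissible} if $N\to\infty$ and $\vartheta$ converges in $\cP\times\R^n$. Moving $c$ by $o(N)$ does not change the limit. An estimate $O(N^{-h})$ is required to hold along every admissible sequence, or equivalently, uniformly on compact sets.

\begin{lemma}\label{lem:pick}
Let $W\ge0$ be a family of polynomial growth in $N$ that is not $O(N^{-h})$. Then there is an admissible sequence along which $N^hW(c)\to\infty$ and $W\le2W(c)$ within distance $\log N$ of $c$.
\end{lemma}

\begin{proof}
Start with an admissible sequence along which $N^hW\to\infty$. Whenever the second condition fails, move to a point that violates it. Each move doubles $W$, so the process stops after $O(\log N)$ moves.
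\end{proof}

We say that $W$ has an \emph{expansion of length $K$} if
\[
W=\sum_{h<K}N^{-h}G_h(\vartheta)+R,
\]
where the $G_h$ are real-analytic and the $j$th differences of $R$ are $O(N^{-K-j})$ for all $j\ge0$. The coefficients are unique, by density of rational points. An expansion of every length is called \emph{complete}. Taylor's formula and the Leibniz rule for differences give two rules.
\begin{itemize}
\item An analytic function of families with expansions of length $K\ge1$ has an expansion of length $K$.
\item A shifted first difference of a family with an expansion of length $K\ge0$ has an expansion of length $K+1$, with $G_0=0$.
\end{itemize}

\begin{lemma}\label{lem:boot}
Let $d\in\{1,2\}$, and let the family $\varphi$ satisfy a finite analytic system $E(\pi,D^d\varphi)=0$. Here $D^d\varphi$ is a list of shifted $d$th differences, and $\pi$ is a list of families with complete expansions. Freeze the system at $\vartheta$ by replacing $\pi$ with its leading coefficient. Suppose that for each $\vartheta$ there is a polynomial $\Phi_\vartheta$ on $\Lambda$, of degree at most $d$, with the following properties.
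\begin{enumerate}
\item[(i)] Along admissible sequences with limit $\vartheta$, the $d$th differences of $\varphi$ converge to those of $\Phi_\vartheta$.
\item[(ii)] If $V$ has bounded $d$th differences on $\Lambda$ and solves the linearisation of the frozen system at $\Phi_\vartheta$, then its $d$th differences vanish.
\end{enumerate}
Then the $d$th differences of $\varphi$ have complete expansions.
\end{lemma}

\begin{proof}
We show by induction on $h$ that the $(d+h)$th differences of $\varphi$ are $O(N^{-h})$. The case $h=0$ follows from (i). For $h\ge1$, let $v$ be an $h$th difference of $\varphi$. Take one difference of the system using the mean value formula, and the other $h-1$ using the Leibniz rule. The result is a linear system for $D^dv$. By (i), its coefficients converge to those of the frozen linearisation. Its remaining terms involve only differences of $\pi$ and lower differences of $D^d\varphi$, of total order $h$, and so are $O(N^{-h})$.

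Let $W$ be the largest absolute value of a $d$th difference of $v$ at $c$. If $W$ is not $O(N^{-h})$, choose a sequence by Lemma~\ref{lem:pick}. Modulo polynomials of degree less than $d$, a subsequence of $v(c+\cdot)/W(c)$ converges pointwise. The limit solves the linearised system, and its $d$th differences are bounded and not all zero. This contradicts (ii) and completes the induction.

Let $Z$ be the list of distinct $d$th differences of $\varphi$ along a fixed basis chosen from the $\xi_{ik}$. We have shown that $Z$ has an expansion of length $0$. Every shifted $d$th difference is a linear combination of entries of $Z$ and of a finite list $DZ$ of their shifted first differences. So the system takes the form $\widetilde E(\pi,Z,DZ)=0$, and setting $DZ=0$ gives the system for polynomials of degree $d$. By (ii), $\partial_Z\widetilde E$ is injective at the limiting point.

Choose a square subsystem with invertible Jacobian. By (i) and the implicit function theorem, $Z=\Gamma(\pi,DZ)$ for $\vartheta$ near a given point and $N$ large, where $\Gamma$ is analytic. By the two rules above, an expansion of $Z$ of length $K$ yields one of length $K+1$. The locally defined coefficients glue together, by uniqueness.
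\end{proof}

To verify (ii) we use the theorem of Choquet and Deny~\cite{CD}: a bounded function on $\Lambda$ that is harmonic for a random walk whose steps generate $\Lambda$ is constant.

\subsection{Second differences}

The next proof uses the fact, familiar from the Evans--Krylov theory~\cite{CC}, that second derivatives of a solution to a convex elliptic equation obey a minimum principle.

\begin{proposition}\label{pro:second}
The second differences of $f_0$ have complete expansions. The leading term of $P_{ik,jl}$ is $\lambda'_{ij}\lambda''_{kl}/(\lambda_{il}\lambda_{jk})$, for the solution of Proposition~\ref{pro:curve}.
\end{proposition}

\begin{proof}
\emph{Boundedness.} We have $f_0=O(N^2)$. Let $W$ be the largest absolute value of a second difference of $f_0$ at $c$. If $W$ is not $O(1)$, choose a sequence by Lemma~\ref{lem:pick}. Modulo affine functions, a subsequence of $f_0(c+\cdot)/W(c)$ converges. The limit has bounded second differences and is not affine, contrary to Lemma~\ref{lem:rigid}.

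\emph{Convergence.} Fix $\theta$ and a large constant $C$. Let $\mathcal S$ be the set of solutions of the frozen system on $\Lambda$, modulo affine functions, whose second differences are bounded by $C$. It is compact and translation invariant. It contains every limit point of $f_0(c+\cdot)$ along admissible sequences with limit $\theta$. We show that its only element is the quadratic solution $\Phi_\theta$.

By \eqref{E1}, each $\Phi\in\mathcal S$ satisfies
\begin{equation}\label{eq:elliptic}
\sum_{i,k}\alpha_i\beta_k\exp\delta_{ik}\Phi(c)=1.
\end{equation}
Put $v=\delta_{jl}\Phi$. Add~\eqref{eq:elliptic} at $c+\xi_{jl}$ and $c-\xi_{jl}$, and subtract twice the equation at $c$. Convexity of the exponential gives
\[
\sum_{i,k}\alpha_i\beta_k\,e^{\delta_{ik}\Phi(c)}\,\delta_{ik}v(c)\le0.
\]
If $v$ attains its infimum at $c$, then every term on the left is non-negative. So $v(c\pm\xi_{ik})=v(c)$ for all $i$ and $k$, and $v$ is constant.

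Let $\mathcal S'$ be any non-empty, compact, translation invariant subset of $\mathcal S$, and let $\kappa$ be the minimum of $\delta_{jl}\Phi(0)$ over $\mathcal S'$. By what we have just shown, the minimisers have $\delta_{jl}\Phi\equiv\kappa$. They again form a non-empty, compact, translation invariant set.

Starting from $\mathcal S$, apply this reduction for a given pair $(j,l)$, and then for all other pairs in turn. We obtain a solution with every $\delta_{ik}\Phi$ constant. By Lemma~\ref{lem:quad} and Proposition~\ref{pro:curve}, it is $\Phi_\theta$. Therefore $\delta_{jl}\Phi\ge\delta_{jl}\Phi_\theta$ for all $\Phi\in\mathcal S$ and all $(j,l)$. Equation~\eqref{eq:elliptic} forces equality. So every element of $\mathcal S$ is quadratic, and equals $\Phi_\theta$.

\emph{Linear stability.} Let $V$ have bounded second differences and solve the linearised system. Linearising~\eqref{eq:elliptic} gives $\sum\alpha_i\beta_k\lambda_{ik}^{-2}\delta_{ik}V=0$. So the second differences of $V$ are bounded harmonic functions, and hence constant. They define a first order deformation of the solution of~\eqref{eq:alg}, which vanishes by Proposition~\ref{pro:curve}.

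The result now follows from Lemma~\ref{lem:boot} with $d=2$.
\end{proof}

\subsection{Marked eigenvalues}

Let $f_n(c)$ be defined like $f_0(c)$, but with $n$ copies of $a_1$ replaced by $x_1,\dots,x_n$.

\begin{proposition}\label{pro:marked}
For every $n\ge0$, the first differences of $\psi=f_{n+1}-f_n$ have complete expansions.
\end{proposition}

\begin{proof}
We use induction on $n$, and write $P_{ik,jl}$ for the quantities formed from $f_n$. By Proposition~\ref{pro:second} and the inductive hypothesis, they have complete expansions with the same leading terms as for $f_0$. Put $\Psi=e^\psi$ and $x=x_{n+1}$. Apply the second formula of~\eqref{eq:der}, and then~\eqref{eq:dj}, with the two added eigenvalues equal to $a_i$ and $x$. With $c^*=c+\xi_{11}-\xi_{i1}$, this gives the linear equations
\begin{gather}
\Psi(c^*)=\sum_k\beta_k\,P_{ik,1k}(c-\xi_{ik})\,\Psi(c^*+\xi_{ik}),\label{eq:L1}\\
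\frac{\Psi(c+\xi_{1l})}{P_{ik,1l}(c)}-\frac{\Psi(c+\xi_{1k})}{P_{il,1k}(c)}=\frac{T(x-a_i)(b_l-b_k)}{N+1}\,\Psi(c+\xi_{1k}+\xi_{il}).\label{eq:L2}
\end{gather}
After division by a value of $\Psi$, they are analytic equations in shifted first differences of $\psi$.

\emph{Boundedness.} By~\eqref{eq:L1}, we have $\Psi(c+\xi_{ik})\le C\Psi(c)$ and $\Psi(c)\le C\max_k\Psi(c+\xi_{ik})$. Combining the first bound with~\eqref{eq:L2} gives $\Psi(c+\xi_{1l})\le C'\Psi(c+\xi_{1k})$ for all $k$ and $l$. Since $\xi_{il}-\xi_{ik}=\xi_{1l}-\xi_{1k}$, the values $\Psi(c+\xi_{ik})$ are all comparable to $\Psi(c)$. So the first differences of $\psi$ are bounded.

\emph{Convergence.} Consider the positive solutions of the frozen equations with $\Psi(0)=1$. By the same bounds they form a compact convex set, which contains all limit points of $\Psi(c+\cdot)/\Psi(c)$. Equation~\eqref{eq:L1} writes each solution as a convex combination of its normalised translates. Hence every extreme point is exponential, say $\Psi(c+\xi_{ik})=\chi_{ik}\Psi(c)$.

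By~\eqref{eq:dict}, the frozen equations with $i=1$ then read
\[
\chi_{1k}^{-1}-\chi_{1l}^{-1}=t(x-a_1)(w_l-w_k),\qquad\sum_k\beta_ks_k\chi_{1k}=1.
\]
So $\chi_{1k}^{-1}=\kappa-t(x-a_1)w_k$ for some $\kappa$. The sum has negative derivative in $\kappa$ on the interval where all $\chi_{1k}$ are positive, so $\kappa$ is unique. The ratio $\chi_{ik}/\chi_{1k}$ is independent of $k$, and is determined by~\eqref{eq:L1}. Thus there is only one exponential solution, and it has no non-zero first order deformation. By the Krein--Milman theorem it is the only positive solution.

\emph{Linear stability.} Linearising~\eqref{eq:L1} in $\psi$ gives $V(c)=\sum_k\pi_{ik}V(c+\xi_{ik})$ for each $i$, with positive weights of sum one. If the first differences of $V$ are bounded, then they are constant by the Choquet--Deny theorem. They define a first order deformation of $\chi$, and so vanish.

Now apply Lemma~\ref{lem:boot} with $d=1$.
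\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Existence and uniqueness of the spectral curve are contained in Proposition~\ref{pro:curve}.

\emph{Existence of the expansions.} Both $\sum x\partial_x$ and $\sum y\partial_y$ act on $\log J$ as $T\partial_T$. The first formula of~\eqref{eq:der} and its limit $x'\to x$ therefore give, with $T=tN$,
\begin{align*}
\partial_t\big(t\,\partial_tf_0\big)&=N^2\sum_{i,k}\alpha_i\beta_k\,a_ib_k\exp\delta_{ik}f_0(c),\\
\partial_t(f_{n+1}-f_n)&=N(x_{n+1}-a_1)\sum_k\beta_kb_k\exp\big[\delta_{1k}f_n(c)+\Delta_{1k}(f_{n+1}-f_n)(c)\big].
\end{align*}
By Propositions~\ref{pro:second} and~\ref{pro:marked}, the sums on the right have complete expansions. These are uniform down to $t=0$, where every $f_n$ vanishes. Integrating in $t$, we find that
\[
\log I_N(\theta;x_1,\dots,x_n)\sim\sum_{j\ge0}N^{2-j}G_j(\theta,x_1,\dots,x_n)
\]
uniformly on compact subsets of $\cP\times\R^n$, with real-analytic coefficients.

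\emph{Taylor coefficients.} The $d$th derivative of $\log I_N$ in $t$ is a cumulant of a random variable of size $O(N^2)$, so it is $O(N^{2d})$. Suppose that a remainder in the expansion is $O(N^{-K})$. A finite difference quotient with step $N^{-K/(d+1)}$ shows that its $d$th derivative at $t=0$ is $O(N^{2d+2-K/(d+1)})$. Since $K$ is arbitrary, the expansion may be differentiated termwise at $t=0$. Proposition~\ref{pro:ggn} then identifies the Taylor series of the $G_j$.

For $n=0$, the coefficients with $j$ odd have zero Taylor series, so they vanish for all $t\ge0$. The coefficient $F_g=G_{2g}$ has Taylor series $\cH_{g,0}[\rho]$, where $\rho=\sum\alpha_i\delta_{a_i}$. Note that $\partial_{a_i}\cH_{g,0}[\rho]=\alpha_i\,\cH_{g,1}[\rho]'(a_i)$.

Equations~\eqref{eq:main1} and~\eqref{eq:main2} are compatible with translations of $A$ and $B$, so we may take $a_1=b_1=0$. Marking the eigenvalues changes $\rho$ by $N^{-1}\sum_j(\delta_{x_j}-\delta_0)$. So the expansion of the left side of~\eqref{eq:main1} has Taylor series
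\[
\sum_{g\ge0}\sum_{h\ge1}\frac{N^{2-2g-h}}{h!}\sum_{j_1,\dots,j_h=1}^n\cH_{g,h}[\rho](x_{j_1},\dots,x_{j_h}).
\]

\emph{Analytic continuation.} The curve for $(t,a,b)$ is obtained from the curve for $(1,ta,b)$ by rescaling $z$, $x$ and $y$ in a way that preserves $y\,\dd x$. So Proposition~\ref{pro:formal} identifies the coefficients in~\eqref{eq:main1} and~\eqref{eq:main2} for small $t$, provided that $(b,\beta)$ satisfies its hypothesis.

That hypothesis is the non-vanishing of a polynomial in $(b,\beta)$. It holds when $\beta_2,\dots,\beta_q$ are small, since the zeroes of $\sum\beta_k(y-b_k)^{-2}$ then lie in distinct conjugate pairs near $b_2,\dots,b_q$. So it holds on a dense set, and the identities are valid on a non-empty open subset of each connected component of $\{t>0\}\subset\cP\times\R^n$.

The coefficients $G_j$ and the spectral curve extend holomorphically to a connected complex neighbourhood of such a component. By Proposition~\ref{pro:curve} we may choose it so that the zeroes of $\dd x$ avoid the zeroes of $\dd y$ and the paths of integration. The $F_{g,h}$ are then holomorphic away from the hypersurface on which zeroes of $\dd x$ collide. The complement of this hypersurface is connected, so the identities hold throughout it. This proves Theorem~\ref{thm:main}. \qed

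\section{Applications}\label{sec:app}

\subsection{Resonant multiplicities}

For $\theta\in\cP$, put $\Pi_{ik}=\alpha_i\beta_k\lambda_{ik}^{-2}$. This matrix has row sums $\alpha$ and column sums $\beta$. By~\eqref{eq:der},
\[
N^{-2}\partial_{a_i}\partial_{b_k}\log I_N=t\alpha_i\beta_k\exp\delta_{ik}f_0,
\]
so Proposition~\ref{pro:second} gives
\begin{equation}\label{eq:mixed}
\partial_{a_i}\partial_{b_k}F_0=t\,\Pi_{ik}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Changing one eigenvalue changes $\log I_N$ by $O(N)$. So $N^{-2}\log I_N$ is Lipschitz in $(\alpha,\beta)$, uniformly in $N$. Its limit at a resonant pair therefore exists, and is the locally uniform limit of $F_0$ over nearby non-resonant pairs.

Suppose that $\sigma=\alpha_1+\dots+\alpha_{i_0}-\beta_1-\dots-\beta_{k_0}$ vanishes at the resonant pair. At a nearby non-resonant pair, put
\[
E_+=\sum_{i\le i_0,\ l>k_0}\Pi_{il},\qquad E_-=\sum_{j>i_0,\ k\le k_0}\Pi_{jk},\qquad E=\max(E_+,E_-).
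\]
Then $E_+-E_-=\sigma$. Let $i\le i_0<j$ and $k\le k_0<l$. The first equation of~\eqref{eq:alg} reads
\[
\frac1{\lambda'_{ij}}=\sum_{m}\sqrt{\frac{\Pi_{im}\Pi_{jm}}{\alpha_i\alpha_j}}.
\]
In each term one of the two entries is at most $E$, so $1/\lambda'_{ij}\le C\sqrt E$. Similarly $1/\lambda''_{kl}\le C\sqrt E$.

The Ptolemy relation gives $\lambda_{il}\lambda_{jk}\ge t(a_j-a_i)(b_l-b_k)\lambda'_{ij}\lambda''_{kl}$. Summing over the indices, we obtain $E_+E_-\le C'E^2/t^2$, with $C'$ locally uniform in $(a,b,\alpha,\beta)$. For $t^2\ge2C'$ it follows that $E\le2|\sigma|$. By~\eqref{eq:mixed}, the derivative $\partial_{a_1}\partial_{b_q}$ of the limit at the resonant pair vanishes for all large $t$, in the sense of distributions.

For small $t$, on the other hand, the solution of~\eqref{eq:chart} is analytic across the resonance, by the implicit function theorem at $t=0$. So the same derivative is positive for small $t>0$. The limit therefore cannot be real-analytic at every point of the ray $t>0$.
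\end{proof}

\subsection{Two eigenvalues}

For $p=q=2$, the matrix $\Pi$ has one free parameter. The system~\eqref{eq:alg} reduces to the single equation
\begin{multline*}
t(a_2-a_1)(b_2-b_1)=\big(\sqrt{\Pi_{11}\Pi_{21}}+\sqrt{\Pi_{12}\Pi_{22}}\big)\big(\sqrt{\Pi_{11}\Pi_{12}}+\sqrt{\Pi_{21}\Pi_{22}}\big)\\
\times\Big(\frac1{\sqrt{\Pi_{12}\Pi_{21}}}-\frac1{\sqrt{\Pi_{11}\Pi_{22}}}\Big).
\end{multline*}
If $\alpha\ne\beta$, then the right side tends to infinity as $\Pi_{12}\Pi_{21}\to0$, so every coupling is reached. If $\alpha=\beta$, then $\Pi_{12}=\Pi_{21}$ and the right side stays below $(\sqrt{\alpha_1}+\sqrt{\alpha_2})^2$. The spectral curve then ceases to exist at
\[
t=\frac{(\sqrt{\alpha_1}+\sqrt{\alpha_2})^2}{(a_2-a_1)(b_2-b_1)}.
\]
This is the critical separation at which Delvaux and Kuijlaars~\cite{DK1} found a Painlev\'e~II transition. Theorems~\ref{thm:main} and~\ref{thm:res} show that, for any number of eigenvalues, a phase transition occurs exactly when there is a resonance.

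\end{document}
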